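\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Sol{\operatorname{Sol}}
\newcommand\loc{\operatorname{loc}}
\newcommand\gr{\operatorname{gr}}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cL{\mathcal L}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\numberwithin{equation}{section}

\begin{document}
\title{A dichotomy for localizing subcategories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cT$ be a compactly generated triangulated category whose compact objects form an essentially countable category. If every localizing subcategory of $\cT$ is closed under pure subobjects, then the localizing subcategories form a set and are all coreflective. We prove that, unless $0^\#$ exists, in every other case they form a proper class and some of them are not coreflective. This determines which of these categories need large cardinals for their localizations to exist. If closure under pure subobjects fails for the subcategory generated by a countable object, then the proper class is obtained in ZFC. We show that this happens for spectra.
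\end{abstract}
\subjclass[2020]{18G80, 55P42, 55P60, 03E75}
\maketitle

\begin{center}
{\sc Introduction}
\end{center}

The aim of this article is to decide which stable homotopy categories have only a set of localizing subcategories, and which of them need large cardinals in order that all their localizing subcategories be coreflective. Both problems go back to~\cite{HPS}. Casacuberta, Guti\'errez and Rosick\'y proved in \cite[Theorem~3.9]{CGR} that Vop\v{e}nka's principle makes every localizing subcategory singly generated and coreflective in any triangulated category with combinatorial models. They left open whether such an axiom is needed. It is not needed where the localizing subcategories have been classified, as in the derived category of a commutative noetherian ring~\cite{N1}. We show that the two problems are governed by one and the same condition, which mentions neither set theory nor a classification.

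Let $\cT$ be a compactly generated triangulated category \emph{of countable type}; that is, with only countably many compact objects up to isomorphism and countably many morphisms between them. Examples are the homotopy category of spectra and the derived category of any countable ring. Neither a model nor a tensor product is assumed. We call $\cT$ \emph{tame} if all its localizing subcategories are closed under pure subobjects, and \emph{wild} otherwise. It is easy to see that a tame category has at most $2^{2^{\aleph_0}}$ localizing subcategories, all of them singly generated and coreflective.

Our main result, Theorem~\ref{main}, is the converse. Assume that $0^\#$ does not exist, as is the case if $V=L$. Then \emph{every wild category has a proper class of localizing subcategories, a proper class of cohomological Bousfield classes, and a localizing subcategory that is not coreflective}. Thus the conclusion of \cite[Theorem~3.9]{CGR} for localizing subcategories holds outright in tame categories and has large-cardinal strength in all the others. The same dichotomy answers Neeman's question \cite[Problem~7.2]{N3} on single generation for these categories, and shows that the bijection asked for in \cite[Problem~7.3]{N3} fails in the wild ones.

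Some set-theoretical hypothesis is unavoidable in the assertion about coreflections, by~\cite{CGR}. Much of the rest holds in ZFC. If a \emph{countable} object $W$ has a pure subobject outside the localizing subcategory generated by~$W$, then both proper classes exist without any hypothesis (Theorem~\ref{zfc}). It follows that $\cT$ is tame if and only if each localizing subcategory is generated by its countable objects. In Section~\ref{EX} we exhibit such a $W$ in spectra. Hence spectra have a proper class of cohomological Bousfield classes, although there is only a set of homological ones by Ohkawa's theorem~\cite{O}. This contradicts \cite[Conjecture~1.2]{Ho} and \cite[Conjecture~9.1]{HP}.

These two conjectures are recorded as open in~\cite{BCHSZ}, where their analogues are disproved for certain localizations of spectra. The problem of set versus class for commutative rings is recalled in~\cite{BGS}. Stanley \cite{St} found a proper class of $t$\nobreakdash-structures in the derived category of~$\Z$, which is tame, so closure under fibres changes the problem substantially. Further relations between localizations and large cardinals are studied in \cite{BCMR} and~\cite{CG}.

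The proof starts from the observation that a pure subobject which escapes from a localizing subcategory produces an abelian group in which every sequence has a sum. Systems of equations involving these sums can be realized by objects of~$\cT$. We choose the systems by a prediction principle and prove that the resulting objects are so rigid that they do not generate the pure subobject we started from. The prediction principle is a variant of Shelah's Black Box \cite{CoG},~\cite{EM}, combined with almost free families as in~\cite{Sh}. The use of filtrations by rigid objects to obtain an abelian subcategory goes back to Ringel~\cite{Ri}. Here, however, the endomorphism rings need not be fields and the objects are far from compact, and most of our work is spent on these two difficulties.

As in \cite{CGR}, we use sequences indexed by all the ordinals. They may be read in G\"odel--Bernays set theory with global choice, which is conservative over ZFC.

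\section{Purity in triangulated categories}
\label{PUR}

We begin by collecting the facts that we need and disposing of the tame case. Throughout the article, $\cT$ is compactly generated and of countable type.

For a class of objects $\cD$, we denote by $\loc(\cD)$ the smallest triangulated subcategory that contains $\cD$ and is closed under coproducts. We denote by $\cD^\perp$ the class of objects $Y$ with $\cT(\Sigma^nX,Y)=0$ for all $X\in\cD$ and $n\in\Z$, and define ${}^\perp\cD$ dually. A \emph{cohomological Bousfield class} is a class ${}^\perp\{Y\}$. A localizing subcategory $\cL$ is \emph{closed} if $\cL={}^\perp(\cL^\perp)$. A localizing subcategory generated by a set is singly generated, hence coreflective, hence closed; see \cite[Proposition~3.8 and Theorem~1.4]{CGR}.

\subsection{Flat modules}

Let $\cC$ be a skeleton of the compact objects. A \emph{module} is an additive functor from $\cC^{\rm op}$ to abelian groups, and its \emph{elements} are those of its values. Suspension acts on modules. We write $B^{(I)}$ for a direct sum of copies of~$B$. A module is flat if and only if it is cohomological. Hence injective modules are flat, and if two terms of a short exact sequence are flat then so is the third.

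For $X\in\cT$, let $hX$ be the restriction of $\cT(-,X)$ to~$\cC$. We call $X$ \emph{countable} if $hX$ is countable. A morphism $B\to W$ is a \emph{pure monomorphism}, and $B$ a \emph{pure subobject} of $W$, if $hB\to hW$ is injective. We use Adams representability in the following form; see \cite{N2}, \cite{CS} and \cite[\S11]{Be}. The functor $h$ is full and reflects isomorphisms, its essential image consists of the flat modules, these have projective dimension at most~$1$, and there are exact sequences
\begin{equation}
\label{uct}
0\to\Ext^1(h\Sigma X,hY)\to\cT(X,Y)\to\Hom(hX,hY)\to0.
\end{equation}

A \emph{filtration} of a module $X$ is a continuous well-ordered chain of submodules $X_\xi$ from $0$ to $X$, and its \emph{layers} are the quotients $X_{\xi+1}/X_\xi$. By Eklof's lemma \cite{EM}, $\Ext^1(-,Y)$ vanishes on $X$ if it vanishes on the layers.

\begin{lemma}
\label{flat}
Let $A$ be a flat module.
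\begin{itemize}
\item[{\rm (a)}] $A$ has injective dimension at most $1$.
\item[{\rm (b)}] $A$ has a filtration with countable flat layers.
\item[{\rm (c)}] $\Ext^1(A,B^\omega/B^{(\omega)})=0$ for every module $B$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose injective modules $I_0\supseteq A$ and $I_1\supseteq I_0/A$. The quotient $F=I_1/(I_0/A)$ is flat, so $\Ext^1(F,I_0/A)=\Ext^2(F,A)=0$. Thus $I_0/A$ is a summand of $I_1$, which proves~(a). Since $\cC$ is countable, every element of a flat module lies in a countable cohomological submodule, and (b) follows.

In (c) we may therefore assume that $A$ is countable, hence the colimit of a sequence of representable modules with transition maps~$f_n$. We have to solve equations $q_n-f_n^*q_{n+1}=r_n$, for $n<\omega$, in $B^\omega/B^{(\omega)}$. Choose representatives of the $r_n$ and solve the first $k$ equations in the $k$th coordinate.
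\end{proof}

We call a class of modules \emph{wide} if it is closed under kernels, cokernels, extensions and direct sums, and therefore under colimits. If $\cX$ is wide, then
\begin{equation}
\label{pullback}
\{X\in\cT\mid h\Sigma^nX\in\cX\text{ for all }n\}
\end{equation}
is localizing. If $Y$ is flat, then the modules on which $\Hom(-,Y)$ and $\Ext^1(-,Y)$ both vanish form a wide class, as in~\cite{GL}. Indeed, the first condition passes to quotients and the second to submodules, so both pass to images, and the long exact sequence does the rest. For a localizing subcategory $\cL$, let $\cW_\cL$ be the intersection of these classes for all $Y\in h(\cL^\perp)$. If $\cL$ is closed, then $X\in\cL$ if and only if $hX\in\cW_\cL$, by~\eqref{uct}.

\subsection{Submodels}

Fix an infinite cardinal $\kappa$. Let $\chi$ be a regular cardinal so large that all the sets under consideration belong to $H(\chi)$, and equip $H(\chi)$ with a well-ordering. By a \emph{submodel} we mean an elementary substructure $N$ of $H(\chi)$ of cardinality $\kappa$ with $\kappa+1\subseteq N$ and $\cC\in N$. Every element of $N$ of cardinality at most $\kappa$ is then a subset of~$N$.

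A statement holds for \emph{almost all} $N$ if there is a parameter $p\in H(\chi)$ such that it holds whenever $p\in N$. Given such statements with parameters $p_i$, a submodel containing the function $i\mapsto p_i$ satisfies the $i$th statement for every $i\in N$. For a module $X\in N$, let $X_N$ be the submodule formed by the elements that lie in~$N$. By elementarity, this operation preserves exact sequences that belong to $N$. It takes a direct sum or directed union that belongs to $N$ to the corresponding sum or union over the indices in~$N$.

\subsection{Tame categories}

A \emph{witness} is a pure monomorphism $B\to W$ with $B\notin\loc(W)$. Thus $\cT$ is wild if and only if it has a witness. The \emph{size} of the witness is $|hW|+\aleph_0$.

\begin{propo}
\label{tame}
Let $\cL$ be a localizing subcategory of $\cT$.
\begin{itemize}
\item[{\rm (a)}] If $\cL$ is closed under pure subobjects, then it is generated by its countable objects.
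\item[{\rm (b)}] The converse holds if $\cT$ has no countable witness.
\end{itemize}
At most $2^{2^{\aleph_0}}$ localizing subcategories are generated by countable objects, and each of them is singly generated.
\end{propo}

\begin{proof}
There are at most $2^{\aleph_0}$ countable objects up to isomorphism, which gives the last assertion. For (a), let $\cL'$ be generated by the countable objects of $\cL$, and let $X\in\cL$. Filter $hX$ as in Lemma~\ref{flat}(b). The terms come from pure subobjects of $X$, so the layers come from countable objects of $\cL$. Hence $hX\in\cW_{\cL'}$ and $X\in\cL'$.

For (b), let $\kappa=\aleph_0$. The modules $M$ with $M_N\in\cW_\cL$ for almost all $N$ form a wide class, which contains $hX$ for every countable $X\in\cL$, hence for every $X\in\cL$. Let $B\to X$ be a pure monomorphism with $X\in\cL$. For almost all $N$, the modules $(hB)_N\subseteq(hX)_N$ are flat and the larger one comes from a countable object of $\cL$. By hypothesis, so does the smaller one. Thus $hB$ is a directed union of modules in $\cW_\cL$, and $B\in\cL$.
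\end{proof}

\section{Equations with infinite sums}
\label{EQ}

This section is purely combinatorial. We construct large systems of equations whose small parts can be solved freely, but which have no nonzero solution in any small group.

\subsection{Summation groups and free systems}

A \emph{summation group} is an abelian group $V$ with a homomorphism $\tau\colon V^\omega\to V$ that extends the sum of finitely supported sequences. Homomorphisms of summation groups commute with~$\tau$. Their kernels, cokernels and limits are formed on the underlying groups.

A \emph{system} $S=(G,E)$ consists of a set $G$ of \emph{variables} and a set $E$ of \emph{equations}. Each $e\in E$ has a \emph{target} $t_e\in G$ and a sequence of \emph{pairs} $(y_{e,n},y'_{e,n})\in G^2$, for $n<\omega$, all these variables being distinct. The set of entries of the pairs is the \emph{ladder} of~$e$. A \emph{solution} in $V$ is a function $v\colon G\to V$ such that
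\begin{equation}
\label{eq}
v(t_e)-\tau\bigl((v(y_{e,n})-v(y'_{e,n}))_{n<\omega}\bigr)=0\qquad\text{for all }e\in E.
\end{equation}
The solutions form an abelian group $\Sol(S,V)$.

For an infinite cardinal $\lambda$, a family of countably infinite sets is \emph{$\lambda$-free} if any $\lambda$ or fewer of its members have pairwise disjoint cofinite subsets, which we call \emph{tails}. In particular, two members have finite intersection. A system is $\lambda$-free if its family of ladders is.

\begin{lemma}
\label{solve}
Let $S=(G,E)$ be $\kappa$-free with $|E|\le\kappa$, and let $D\subseteq G$ meet each ladder in a finite set. Impose for each $c\in D$ one condition of the form $v(c)=b_c$ or $v(c)=v(c')+b_c$, where $b_c\in V$ and $c'\notin D$. Then these conditions can be satisfied together with the equations \eqref{eq}, even with arbitrary right-hand sides.
\end{lemma}

\begin{proof}
Choose disjoint tails $L_e$ that miss $D$, and eliminate the variables in $D$ by substitution. Apart from the terms indexed by $L_e$, the equation $e$ now involves a finite set of variables $F_e$. Write $e\to e'$ if $F_e$ meets $L_{e'}$. Each $e$ has finitely many successors, so $E$ is the union of a well-ordered sequence of disjoint countable sets whose initial unions are closed under successors. Order each of these sets in type at most~$\omega$.

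In the resulting well-ordering of $E$, each $e$ has only finitely many $e'\le e$ with $e'\to e$. Hence there is a variable $z_e\in L_e$ outside $F_{e'}$ for all $e'\le e$. It occurs in no earlier equation, and it occurs in $e$ exactly once, with coefficient $\pm1$. Set all other variables outside $D$ equal to zero and solve for the $z_e$ by recursion.
\end{proof}

A subsystem $S_0\subseteq S$ is \emph{saturated} if the ladder of each equation outside $S_0$ contains only finitely many variables of~$S_0$. It is \emph{finite} if it has finitely many equations, and finitely many variables besides those occurring in them. Finite subsystems of a $\kappa$-free system are saturated. For $S$ as in Lemma~\ref{solve}, the lemma shows that \emph{$\Sol(S,-)$ is exact and every solution of a saturated subsystem extends to $S$}. In particular, a given variable can take any value.

A \emph{basis} of a finite subsystem $S_0$ is a cofinite set $T$ of its variables such that restriction $\Sol(S_0,V)\to V^T$ is bijective for all~$V$. We obtain one by removing from each ladder a variable that occurs in no other equation of~$S_0$. If there is only one equation, any one of its variables may be removed.

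\subsection{A prediction principle}

We consider the following statement.
\begin{itemize}
\item[${\rm F}(\lambda)$:] For arbitrarily large strong limit cardinals $\mu$ of cofinality $\omega$, there is a $\lambda$-free family of $2^\mu$ countably infinite subsets of~$\mu$.
\end{itemize}
Since $\mu^{\aleph_0}=2^\mu$ for such $\mu$, the branches of the tree $\mu^{<\omega}$ show that ${\rm F}(\aleph_0)$ is a theorem of ZFC. We write (F) for the assertion that ${\rm F}(\lambda)$ holds for every~$\lambda$. \emph{If $0^\#$ does not exist, then {\rm (F)} holds.} Indeed, Jensen's covering theorem then gives $2^\mu=\mu^+$ and $\square_\mu$ for every such $\mu$; see~\cite{J}. By a theorem of Shelah, $\square_\mu$ implies the principle ${\rm ADS}_\mu$, which provides a $\mu$-free family of $\mu^+$ countably infinite subsets of $\mu$; see \cite[\S4]{CFM}.

Let $\theta=\theta^{\aleph_0}$ be infinite and let $\mu>\theta$ be a strong limit of cofinality~$\omega$. Choose cardinals $\nu_0<\nu_1<\cdots$ with supremum $\mu$, each of the form $(2^\rho)^+$ with $\rho\ge\theta$. The \emph{level} of an ordinal $a<\mu$ is the least $n$ with $a<\nu_n$, and we put $\nu(a)=\nu_n$. Let $G$ be a disjoint union of sets $G_a$ of cardinality $\nu(a)$, for $a<\mu$. A \emph{task} consists of the following data:
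\begin{itemize}
\item sets $P_a$ of $\nu(a)$ ordered pairs of distinct elements of $G_a$, with union~$P$;
\item pairwise disjoint sets $\Pi_k\subseteq G$ of cardinality at most $\theta$, for $k\in P$, such that $\Pi_k$ contains the entries of $k$;
\item for each $a<\mu$, a set of at most $\theta$ members of $P$, said to be \emph{forbidden} by~$a$;
\item a nonempty countable set $T\subseteq G$.
\end{itemize}
An \emph{answer} to the task in a system $(G,E)$ is a family of equations $e_t$ with targets $t\in T$, whose pairs are all distinct and form a set $P^*\subseteq P$ with the following properties.
\begin{itemize}
\item[(A1)] If $P_a$ meets $P^*$, then $a$ forbids no member of $P^*$.
\item[(A2)] The ladder of any equation other than the $e_t$ meets $\Pi_k$ for only finitely many $k\in P^*$.
\end{itemize}
We call $(G,E)$ a \emph{black box of type $(\theta,\mu)$} if $|E|=2^\mu$, any two variables occur in a common equation, and every task has an answer.

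\begin{propo}
\label{box}
If there is a $\lambda$-free family of $2^\mu$ countably infinite subsets of $\mu$, then there is a $\lambda$-free black box of type $(\theta,\mu)$.
\end{propo}

\begin{proof}
At most $\mu$ members of the family are bounded. Discard them, and shrink the others to infinite sets that meet each level at most once. Every equation will be assigned its own member $s$ of the family, and all but finitely many variables of its ladder will lie in $\bigcup_{a\in s}G_a$. This ensures $\lambda$-freeness. Begin with one equation for each two distinct variables $t,t'$, with target $t$ and with $t'$ in its ladder.

Enumerate the tasks in type $2^\mu$ and answer them in turn. Given a task, take unused members $s_t$ of the family for $t\in T$. Remove finitely many points from each, so that they become disjoint and each level meets only finitely many of them. Their union is then a cofinal sequence $b_0<b_1<\cdots$. Delete from each $P_{b_m}$ the pairs that are forbidden by some $b_{m'}$ or have an entry in $T$. There remain $\nu(b_m)$ pairs.

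A \emph{selection} is a choice of one remaining pair for every $m$. Each selection defines equations $e_t$ satisfying (A1). There is a set of $2^\mu$ selections any two of which share only finitely many pairs: for $x\in\prod_m\nu(b_m)$, let the $m$th pair encode $(x_0,\dots,x_m)$.

If $H\subseteq G$ has cardinality at most $\theta$, then $H$ meets $\Pi_k$ for at most $\theta$ pairs $k$. Hence at most $\theta^{\aleph_0}=\theta$ of our selections contain infinitely many such pairs. Discard those selections whenever $H$ is a ladder already constructed, or the union of the sets $\Pi_k$ attached to the pairs of an earlier answer. Fewer than $2^\mu$ selections are discarded, and we use one of the others. The first kind of $H$ ensures (A2) for the new answer and the old equations. The second kind preserves (A2) for the old answers.
\end{proof}

\begin{coro}
\label{nosol}
If $S$ is a black box of type $(\theta,\mu)$ and $|V|\le\theta$, then $\Sol(S,V)=0$.
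\end{coro}

\begin{proof}
Given a solution $v$, choose in each $G_a$ a set of $\nu(a)$ disjoint pairs on each of which $v$ is constant. Every variable $t$ is the target of an equation made of such pairs, so $v(t)=0$.
\end{proof}

\subsection{Isomorphic submodels along a ladder}

A sequence $\cS$ of $\kappa$-free black boxes $S_j$ of types $(\theta_j,\mu_j)$, indexed by ordinals, is \emph{admissible} if $\theta_j^\kappa=\theta_j$ for all $j$ and, whenever $i<j$, we have $2^{\mu_i}\le\theta_j$ and $S_j$ is $\mu_i^+$-free. For the results in ZFC a single black box will suffice.

If a system $S$ belongs to a submodel $N$, its variables and equations in $N$ form a subsystem $S_N$. We need the following remark.
\begin{itemize}
\item[$(*)$] Let $K$ be an elementary substructure of $H(\chi)$ closed under countable sequences, with $\kappa+1\subseteq K$ and $\cC\in K$. Then $M=N\cap K$ is a submodel, and $S_M$ is saturated in $S_N$ for every $\kappa$-free $S\in M$.
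\end{itemize}
Indeed, if a ladder has infinite intersection with $K$, then this intersection belongs to $K$ and determines the equation.

\begin{lemma}
\label{twins}
Let $\cS\in H(\chi)$ be admissible, let $S=(G,E)$ be a member of type $(\theta,\mu)$, and let $p\in H(\chi)$. The following holds for almost all $N$.

Let $T,D\in N$, where $T\subseteq G\cap D$ is nonempty and countable and $|D|\le\theta$. Then there are equations $e_t\in N$ of $S$ with targets $t\in T$ and with distinct pairs, and for each of these pairs $k=(y_k,y'_k)$ there are submodels $M_k,M'_k\subseteq N$ containing $p$ and an isomorphism $\pi_k\colon M_k\to M'_k$, such that:
\begin{itemize}
\item[{\rm (a)}] $\pi_k(y_k)=y'_k$, and $\pi_k$ is the identity on $M_k\cap M'_k$. The symmetric difference $M_k\triangle M'_k$ is disjoint from $D$ and from $M_l\cup M'_l$ for $l\ne k$.
\item[{\rm (b)}] If $M$ is $M_k$ or $M'_k$ and $S'\in M$ is a member of $\cS$, then $S'_M$ is saturated in $S'_N$.
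\item[{\rm (c)}] Let $S'\in N$ be a member of $\cS$, and let $I$ be a set of pairs $k$ with $S'\in M_k\cap M'_k$. For $k\in I$, let $d_k\in\Sol(S'_{M_k},V)$ vanish on the variables in $M_k\cap M'_k$, and put $d_k=0$ for $k\notin I$. Let $w$ be a solution in $V$ of a saturated subsystem of $S'_N$ whose variables lie in~$D$. If $S'=S$, assume for all $t\in T$ that $w(t)$ is defined and equal to $\tau((d_k(y_k))_k)$, where $k$ runs through the pairs of~$e_t$. Then $w$ extends to some $v\in\Sol(S'_N,V)$ with $v-v\pi_k=d_k$ on $S'_{M_k}$ for all $k\in I$.
\end{itemize}
\end{lemma}

\begin{proof}
For $y\in G$, choose $K_y$ as in $(*)$, of cardinality $\theta$, containing $y$, $p$, $S$ and all variables of the members of $\cS$ that precede~$S$. Apply the $\Delta$-system lemma and count isomorphism types. This gives $G'_a\subseteq G_a$ of cardinality $\nu(a)$ and a root $R_a$ such that, for distinct $y,y'\in G'_a$, we have $K_y\cap K_{y'}=R_a$ and there is an isomorphism $K_y\to K_{y'}$ that fixes $R_a$ pointwise and sends $y$ to~$y'$. Call $K_y\triangle K_{y'}$ the \emph{petal} of $(y,y')$. It contains $y$ and~$y'$.

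The set $H=\bigcup_yK_y$ has cardinality $\mu$. If $S'$ comes after $S$, then, by $\mu^+$-freeness, at most $\mu$ ladders of $S'$ have infinite intersection with $H$. Fix disjoint tails for them. Let $K_y^+$ be the union of $K_y$ and all those tails that meet $K_y$ and belong to systems $S'\in K_y$. It has cardinality~$\theta$.

We now choose sets $P_a$ of $\nu(a)$ pairs from $G'_a$, level by level, treating level $n$ in $\nu_n$ steps. We require each new petal to be disjoint from $K_y^+$ for all entries $y$ of earlier pairs. This is possible because fewer than $\nu_n$ points have to be avoided and the sets $K_y\setminus R_a$, for $y\in G'_a$, are disjoint. The chosen petals are pairwise disjoint. Moreover:
\begin{itemize}
\item[$(**)$] if $S'\ne S$, then a ladder of $S'$ meets the petals of only finitely many chosen pairs whose root contains $S'$.
\end{itemize}
For $S'$ before $S$ it meets none. For $S'$ after $S$, each of the fixed tails meets at most one.

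Let $N$ contain all these data, and let $T$ and $D$ be given. Define a task by letting $\Pi_k$ be the intersection of the petal of $k$ with $G$, and letting $a$ forbid $k$ if the petal of $k$ meets $R_a\cup D$. The task belongs to $N$, so it has an answer in~$N$. For its pairs, put $M_k=N\cap K_{y_k}$ and $M'_k=N\cap K_{y'_k}$. The isomorphism $K_{y_k}\to K_{y'_k}$ belongs to $N$, so it restricts to an isomorphism $\pi_k$. Part (a) follows from (A1), and (b) from~$(*)$.

For (c), impose the conditions that $v$ extend $w$ and that $v(c)=v(\pi_kc)+d_k(c)$ for $k\in I$ and all variables $c\in M_k\setminus M'_k$. If $S'=S$, impose also $v(y_k)=v(y'_k)$ for $k\notin I$. By (a), these conditions have the form allowed in Lemma~\ref{solve}. Set aside the equations of the domain of $w$, those in $M_k\setminus M'_k$ for $k\in I$, and, if $S'=S$, the~$e_t$.

Consider a remaining equation of $S'_N$. Its ladder meets the domain of $w$ in a finite set. It meets only finitely many of the relevant petals, by (A2) or $(**)$. It also meets $M_k\setminus M'_k$ in a finite set for each $k\in I$: otherwise the equation would lie in $M_k$ by (b), hence in $M_k\cap M'_k$, and so would its whole ladder. Thus Lemma~\ref{solve} gives a function $v$ satisfying our conditions and the remaining equations.

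The equations of the domain of $w$ hold, and so do the $e_t$, by the assumption on $w(t)$. Finally, if $e\in M_k\setminus M'_k$ with $k\in I$, then $\pi_ke$ lies in no $M_l\setminus M'_l$, so it has already been verified. Since $v=v\pi_k+d_k$ on all variables in $M_k$, the equation $e$ holds too.
\end{proof}

\section{Rigid objects in wild categories}
\label{RIG}

In this section we fix a witness $B\to W$ of size at most $\kappa$. We attach an object of $\cT$ to every system and prove that the objects attached to an admissible sequence do not generate~$B$.

\subsection{Realizing systems}

Since $\loc(W)$ is coreflective and does not contain $B$, there is a nonzero morphism $B\to Y$ with $Y\in\{W\}^\perp$. From now on we also write $B$, $W$, $Y$ for the associated modules, and we put $A=W/B$. Both $\Hom(-,Y)$ and $\Ext^1(-,Y)$ vanish on all suspensions of $W$. Hence $\Hom(-,Y)$ vanishes on those of $A$, and $\Ext^1(-,Y)$ on those of $B$. By \eqref{uct}, the group
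\[
U=\Hom(B,Y)
\]
is nonzero. If $\varepsilon\in\Ext^1(A,B)$ is the class of $W$, then $u\mapsto u_*\varepsilon$ is an isomorphism $\partial\colon U\to\Ext^1(A,Y)$.

By Lemma~\ref{flat}(c), the image of $\varepsilon$ under the diagonal $B\to B^\omega$ comes from a class $\tilde\varepsilon\in\Ext^1(A,B^{(\omega)})$. Each projection $B^{(\omega)}\to B$ sends $\tilde\varepsilon$ to~$\varepsilon$. Replacing $B$, $W$ and $\tilde\varepsilon$ by the direct sums of all their suspensions, we may assume that these data are invariant under $\Sigma$ up to isomorphism. For $u\in U^\omega=\Hom(B^{(\omega)},Y)$, define
\[
\tau(u)=\partial^{-1}(u_*\tilde\varepsilon).
\]
This makes $U$ a summation group.

Fix an extension $\widetilde W$ of $A$ by $B\oplus B^{(\omega)}$ with class $(\varepsilon,-\tilde\varepsilon)$. For a system $S=(G,E)$, let $Z(S)$ be the pushout of
\[
B^{(G)}\longleftarrow(B\oplus B^{(\omega)})^{(E)}\longrightarrow\widetilde W^{(E)}.
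\]
Here the left map has components $\iota_{t_e}$ and $\iota_{y_{e,n}}-\iota_{y'_{e,n}}$ on the summand indexed by $e$, where $\iota_c\colon B\to B^{(G)}$ are the inclusions. There is an exact sequence
\begin{equation}
\label{Z}
0\to B^{(G)}\to Z(S)\to A^{(E)}\to0.
\end{equation}
So $Z(S)$ is flat and we may view it as an object of $\cT$. It is isomorphic to its suspension, and it is the directed union of the modules $Z(S_0)$ for finite subsystems $S_0$.

Suppose that $S$ is $\kappa$-free with at most $\kappa$ equations. The connecting map $U^G\to\Ext^1(A,Y)^E\cong U^E$ of \eqref{Z} is given by the left-hand sides of \eqref{eq}, and it is surjective by Lemma~\ref{solve}. Therefore
\begin{equation}
\label{homZ}
\Hom(Z(S),Y)=\Sol(S,U),\qquad\Ext^1(Z(S),Y)=0.
\end{equation}

Fix an admissible sequence $\cS\in H(\chi)$ with $\theta_j\ge|U|$ for all $j$. All parameters are understood to include $\cS$ and the data just chosen. For a module $X\in N$, write
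\[
H^0_N(X)=\Hom(X_N,Y),\qquad H^1_N(X)=\Ext^1(X_N,Y).
\]
Since $Y$ has injective dimension at most $1$, a short exact sequence in $N$ gives a six-term exact sequence ending in zero, and restriction $\Ext^1(X,Y)\to H^1_N(X)$ is surjective. For a member $S\in N$ of $\cS$ we have $Z(S)_N=Z(S_N)$, so \eqref{homZ} computes $H^*_N(Z(S))$.

\begin{lemma}
\label{global}
Let $S$ be a member of $\cS$ of type $(\theta,\mu)$, and let $|V|\le\theta$. Suppose that, for some module $C$ and almost all $N$, there are isomorphisms $H^1_N(C)\cong\Sol(S_N,V)$ compatible with restriction. Then $V=0$.
\end{lemma}

\begin{proof}
Otherwise some $\Sol(S_N,V)$ has a nonzero element. Lift it to $\Ext^1(C,Y)$ and restrict the lift to all larger submodels. The resulting solutions glue to a nonzero solution of $S$, contrary to Corollary~\ref{nosol}.
\end{proof}

\subsection{Homogeneous submodules}

Let $Z=Z(S)$ with $S$ in $\cS$. We call a submodule $J\subseteq Z$ \emph{homogeneous} if there is a summation subgroup $V_J\subseteq U$ such that, for almost all $N$,
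\[
H^0_N(Z/J)=\Sol(S_N,V_J)\subseteq\Sol(S_N,U)\quad\text{and}\quad H^1_N(Z/J)=0.
\]
The submodules $0$ and $Z$ are homogeneous. A \emph{standard} module is a quotient $Q=J'/J$, where $J\subseteq J'$ are homogeneous in some $Z(S)$. With $V=V_J/V_{J'}$, we have
\begin{equation}
\label{std}
H^0_N(Q)=\Sol(S_N,V),\qquad H^1_N(Q)=0
\end{equation}
for almost all $N$. This identification is compatible with inclusions of submodels. It is also compatible with any isomorphism $\pi\colon M\to M'$ of submodels that is the identity on $M\cap M'$, provided that $M\cap M'$ contains the relevant parameters, since $\pi$ then fixes $B$ pointwise.

\begin{lemma}
\label{shapes}
Let $Z=Z(S)$ with $S$ in $\cS$.
\begin{itemize}
\item[{\rm (a)}] Let $J\subseteq Z$. Suppose that, for almost all $N$, we have $H^1_N(Z/J)=0$ and $H^0_N(Z/J)=\Sol(S_N,V_N)$ for some summation subgroup $V_N\subseteq U$. Then $J$ is homogeneous.
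\item[{\rm (b)}] The union of a well-ordered ascending chain of homogeneous submodules of $Z$ is homogeneous.
\end{itemize}
\end{lemma}

\begin{proof}
A \emph{shape} of $J$ is an isomorphism class of pairs $(S_0,z)$, where $S_0$ is a finite subsystem and $z\in J\cap Z(S_0)$. Since ladders have finite intersections, there are only countably many finite subsystems up to isomorphism. So there are at most $\kappa$ possible shapes, and almost all $N$ contain a representative of each shape of $J$.

If $(S_0,z)\in N$, then $\Sol(S_N,V)$ annihilates $z$ if and only if $\Sol(S_0,V)$ does, because $S_0$ is saturated. Hence, for almost all $N$, whether $\Sol(S_N,V)$ annihilates $J_N$ depends only on $V$ and on the set of shapes of~$J$. In (a), it follows that $\Sol(S_{N'},V_N)\subseteq\Sol(S_{N'},V_{N'})$ for almost all $N$ and~$N'$. Thus $V_N\subseteq V_{N'}$, and equality holds by symmetry.

The same argument shows that $V_J$ depends only on the set of shapes of $J$ when $J$ is homogeneous. So along a chain $(J_\alpha)$ the groups $V_\alpha=V_{J_\alpha}$ take at most $\kappa$ values, and almost all $N$ contain an index for each value. Let $J$ be the union and let $\widehat U=\lim_\alpha U/V_\alpha$. Then $|\widehat U|\le|U|^\kappa$ and
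\[
H^0_N(J)=\lim_{\alpha\in N}\Sol(S_N,U/V_\alpha)=\Sol(S_N,\widehat U).
\]
Hence $H^0_N(Z/J)$ and $H^1_N(Z/J)$ are the groups of solutions in the kernel and in the cokernel of $U\to\widehat U$. The cokernel is zero by Lemma~\ref{global}.
\end{proof}

\subsection{Kernels and images are homogeneous}

Let $\cX$ be the class of modules that have a filtration whose layers are isomorphic to standard modules. For $X\in\cX$, Eklof's lemma gives $H^1_N(X)=0$ for almost all~$N$.

\begin{lemma}
\label{flex}
Let $X\in\cX$. Let $p$ include a filtration of $X$, presentations of its layers $Q_\eta$ as standard modules, and parameters for which \eqref{std} holds for each layer. Apply Lemma~\ref{twins}, where $D$ is the set of variables of a finite subsystem $S_0\in N$ of $S$ and $T$ is a basis of~$S_0$. Given homomorphisms $d_k\colon X_{M_k}\to Y$ that vanish on $X_{M_k\cap M'_k}$, there is a homomorphism $u\colon X_N\to Y$ such that
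\begin{equation}
\label{diff}
u(x)-u(\pi_kx)=d_k(x)\qquad\text{for all $k$ and all }x\in X_{M_k}.
\end{equation}
\end{lemma}

\begin{proof}
We define $u$ on $(X_\eta)_N$ by recursion on $\eta\in N$, so that \eqref{diff} holds whenever $x$ and $\pi_kx$ both lie in $X_\eta$. At limit ordinals we take unions. Given $u$ on $(X_\eta)_N$, extend it in some way to $(X_{\eta+1})_N$, using that $H^1_N(Q_\eta)=0$. We shall correct the extension by an element of $H^0_N(Q_\eta)=\Sol(S'_N,V)$, where $S'$ and $V$ are the system and the group of~$Q_\eta$.

If $x\in X_{M_k}$ lies in $X_{\xi+1}\setminus X_\xi$, then $\xi\in M_k$, and $\pi_kx$ lies in $X_{\pi_k\xi+1}\setminus X_{\pi_k\xi}$. The new instances of \eqref{diff} are those with $\max(\xi,\pi_k\xi)=\eta$. They occur only if $\eta\in M_k\cup M'_k$.

Suppose first that $\eta\in M_k\triangle M'_k$ for some $k$, and let $M$ be the one of these two submodels that contains~$\eta$. By Lemma~\ref{twins}(a), no other pair gives new instances. If the ordinal that corresponds to $\eta$ under $\pi_k$ is larger than $\eta$, there is nothing to do. If it is smaller, then \eqref{diff} prescribes $u$ on $(X_{\eta+1})_M$ in terms of values already defined, and the prescription is satisfied on $(X_\eta)_M$. So the correction is prescribed on $S'_M$. It extends to $S'_N$ by Lemma~\ref{twins}(b).

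Otherwise, let $I$ be the set of $k$ with $\eta\in M_k\cap M'_k$. For $k\in I$ we have $\pi_k\eta=\eta$ and $S'\in M_k\cap M'_k$. The error $d_k-u+u\pi_k$ on $(X_{\eta+1})_{M_k}$ vanishes on $(X_\eta)_{M_k}$ and on $(X_{\eta+1})_{M_k\cap M'_k}$. It therefore defines an element of $\Sol(S'_{M_k},V)$ that vanishes on the variables in $M_k\cap M'_k$. Lemma~\ref{twins}(c) provides the correction. If $S'\ne S$ we take $w$ empty, and if $S'=S$ we take the solution of $S_0$ with the required values on the basis~$T$.
\end{proof}

\begin{propo}
\label{kernel}
Let $Z=Z(S)$ with $S$ in $\cS$, and let $X\in\cX$. The kernel $J$ of any homomorphism $f\colon Z\to X$ is homogeneous.
\end{propo}

\begin{proof}
All assertions below are meant for almost all $N$. Since $Z/J$ embeds in $X$, we have $H^1_N(Z/J)=0$. Let $\Omega_N\subseteq\Sol(S_N,U)$ be the image of $f^*\colon H^0_N(X)\to H^0_N(Z)$. For a variable $t\in N$, let $V_N(t)=\{v(t)\mid v\in\Omega_N\}$.

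We claim that, if $T$ is a basis of a finite subsystem $S_0\in N$, then
\begin{equation}
\label{mix}
\Omega_N\longrightarrow\prod_{t\in T}V_N(t)\quad\text{is surjective.}
\end{equation}
Let $u^t\in H^0_N(X)$ be given for $t\in T$. Use Lemma~\ref{flex}, with $f$ included in~$p$. For each pair $k$ of $e_t$, put $d_k=u^t-u^t\pi_k$, and let $u$ satisfy \eqref{diff}. Since $\pi_kf\iota_{y_k}=f\iota_{y'_k}$, we obtain
\[
(f^*u)(y_k)-(f^*u)(y'_k)=d_kf\iota_{y_k}=(f^*u^t)(y_k)-(f^*u^t)(y'_k).
\]
Both $f^*u$ and $f^*u^t$ satisfy $e_t$, so they agree at $t$. This proves \eqref{mix}.

Let $c\ne c'$ be variables of an equation in $N$. Apply \eqref{mix} to this equation and to the basis that omits $c$, prescribing any value in $V_N(c')$ at $c'$ and zero elsewhere. The value at $c$ is the same up to sign, so $V_N(c')\subseteq V_N(c)$. Any two variables in $N$ occur in a common equation in $N$, so $V_N=V_N(t)$ does not depend on~$t$. Using the ladder as a basis, we see that $V_N$ is closed under $\tau$. Note that $V_{N'}\subseteq V_N$ if $N\subseteq N'$.

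By \eqref{mix}, every element of $\Sol(S_N,V_N)$ agrees on each finite subsystem in $N$ with some element of $\Omega_N$. Hence it annihilates $J_N$, and
\[
\Sol(S_N,V_N)\subseteq H^0_N(Z/J).
\]

For the reverse inclusion, let $C$ be the cokernel of $f$, so that $H^0_N(Z/J)/\Omega_N=H^1_N(C)$. Given $v_N\in H^0_N(Z/J)$, lift its class to some $\gamma\in\Ext^1(C,Y)$. For each larger submodel $N'$, choose $v_{N'}\in H^0_{N'}(Z/J)$ representing the restriction of~$\gamma$. If $N\subseteq N'\subseteq N''$, then the restriction of $v_{N''}$ differs from $v_{N'}$ by an element of $\Omega_{N'}$, which has values in~$V_N$. So the $v_{N'}$ glue to a solution of $S$ in $U/V_N$. This solution is zero by Corollary~\ref{nosol}, so $v_N$ has values in $V_N$. Lemma~\ref{shapes}(a) now applies.
\end{proof}

\begin{propo}
\label{image}
Let $J'$ be homogeneous in $Z'=Z(S')$, let $Q$ be standard, and let $f\colon Q\to Z'/J'$ be injective with image $J/J'$. Then $J$ is homogeneous.
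\end{propo}

\begin{proof}
Let $S$ and $V$ be as in \eqref{std}, let $(\theta,\mu)$ be the type of $S$, and put $V'=V_{J'}$. For almost all $N$ there is an exact sequence
\[
0\to H^0_N(Z'/J)\to\Sol(S'_N,V')\xrightarrow{\,f^*}\Sol(S_N,V)\to H^1_N(Z'/J)\to0.
\]
Let $p$ include $f$ and a parameter for which this holds. For each variable $t$ of $S$, choose $K_t$ as in $(*)$, of cardinality $\theta$ and containing $p$ and $t$. We may assume that $N$ contains the function $t\mapsto K_t$.

Let $v\in\Sol(S'_N,V')$ and let $t$ be a variable of $S_N$. We claim that $(f^*v)(t)=0$ if $S'\ne S$, and also if $S'=S$ and $v(t)=0$. Apply Lemma~\ref{twins} with $T=\{t\}$ and $D=K_t$. In part (c), let $I$ consist of all the pairs, let $d_k=0$, and let $w$ be the restriction of $v$ to $N\cap K_t$. We obtain $v'\in\Sol(S'_N,V')$ that agrees with $v$ on $N\cap K_t$ and satisfies $v'=v'\pi_k$ on every $M_k$. By naturality of $f^*$, the first property gives $(f^*v')(t)=(f^*v)(t)$, and the second gives $(f^*v')(y_k)=(f^*v')(y'_k)$ for all~$k$. The equation $e_t$ proves the claim.

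Thus $f^*=0$ if $S'\ne S$. If $S'=S$, then $(f^*v)(t)=g_t(v(t))$ for additive maps $g_t\colon V'\to V$, which by naturality do not depend on $N$. Every solution of a single equation $e\in N$ extends to $S_N$, so
\[
g_{t_e}\tau\bigl((a_n-a'_n)_n\bigr)=\tau\bigl((g_{y_{e,n}}a_n-g_{y'_{e,n}}a'_n)_n\bigr)
\]
for all $a_n,a'_n\in V'$. Taking one nonzero entry at a time, we see that $g_t$ is the same map for all variables of $e$. Hence it is the same map $g$ for all variables of $S$, and $g$ commutes with~$\tau$.

In either case, the kernel of $f^*$ is the group of solutions of $S'_N$ in a fixed summation subgroup of $V'$, and its cokernel is the group of solutions of $S_N$ in a fixed quotient of $V$. This quotient is zero by Lemma~\ref{global}.
\end{proof}

\begin{theo}
\label{rigid}
Let $(S_j)$ be an admissible sequence with $\theta_j\ge|U|$ for all $j$, indexed by an ordinal or by all the ordinals. Then $B$ does not belong to the localizing subcategory generated by the objects $Z(S_j)$.
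\end{theo}

\begin{proof}
If it did, $B$ would be built from a set of these objects by a set of triangles and coproducts. So we may assume that the sequence and this construction lie in $H(\chi)$, and consider only modules and direct sums in $H(\chi)$.

A homomorphism from a standard module to $Y$ gives, by \eqref{std}, a solution of a whole black box in a subquotient of $U$. It is therefore zero. Hence $\Hom(X,Y)=0$ for all $X\in\cX$, and $B\notin\cX$. All suspensions of the $Z(S_j)$ belong to $\cX$. By \eqref{pullback}, it suffices to show that $\cX$ is wide. Closure under extensions and direct sums is clear.

Call a submodule of a standard module $J''/J'$ \emph{good} if it is $J/J'$ with $J$ homogeneous. Good submodules and the quotients by them are standard. If $Q=J''/J'\subseteq Z/J'$ is standard and $X\in\cX$, then the kernel of any map $Q\to X$ is good. Indeed, the pushout $\widetilde X$ of $Z/J'\leftarrow Q\to X$ is an extension of $Z/J''$ by $X$, and Proposition~\ref{kernel} applies to $Z\to\widetilde X$. Together with Proposition~\ref{image}, this shows that the image of any map between standard modules is good.

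Now let $f\colon X'\to X$ be a map in $\cX$, and denote the layers by $Q'_\alpha$ and $Q_\xi$. For a submodule $I\subseteq X$, let $\gr_\xi I$ be the image of $I\cap X_{\xi+1}$ in $Q_\xi$. The quotient $\overline X=X/I$ has a filtration $(\overline X_\xi)$ with layers $Q_\xi/\gr_\xi I$. We prove by induction on $\alpha$ that $\gr_\xi f(X'_\alpha)$ is good for every $\xi$. Limit steps follow from Lemma~\ref{shapes}(b).

For the successor step, let $I=f(X'_\alpha)$ and consider the induced map $\bar f\colon Q'_\alpha\to\overline X$. Since $\overline X/\overline X_{\xi+1}\in\cX$, the preimage $\bar f^{-1}(\overline X_{\xi+1})$ is good, hence standard. Its image in $Q_\xi/\gr_\xi I$ is therefore good. This image is $\gr_\xi f(X'_{\alpha+1})/\gr_\xi I$, which completes the induction.

It follows that $X/f(X'_\alpha)\in\cX$ for every $\alpha$. In particular the cokernel of $f$ is in $\cX$. The kernel of $f$ has a filtration whose layers are the kernels of the maps $Q'_\alpha\to X/f(X'_\alpha)$, and these are standard.
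\end{proof}

\section{The dichotomy}
\label{DIC}

Theorem~\ref{rigid} says that the objects $Z(S)$ do not generate $B$. The next lemma says that orthogonality to an object that is small compared with $S$ cannot detect this. Its proof is Hunter's counting argument~\cite{Hu}. We keep the notation of Section~\ref{RIG}.

\begin{lemma}
\label{count}
Let $S$ be a black box of type $(\theta,\mu)$, and let $Y'\in\{Z(S)\}^\perp$ satisfy $|\Hom(B,hY')|\le\mu$. Then $Y'\in\{B\}^\perp$.
\end{lemma}

\begin{proof}
By \eqref{uct} and \eqref{Z}, we have $\Ext^1(B,hY')=0$ and
\[
\Hom(B,hY')^G\cong\Ext^1(A,hY')^E.
\]
The left side has at most $2^\mu$ elements, while the right side is zero or has at least $2^{2^\mu}$ elements. So both vanish. Since $\Sigma B\cong B$, the result follows from~\eqref{uct}.
\end{proof}

\begin{theo}
\label{zfc}
Suppose that $\cT$ has a witness of size $\kappa$ and that ${\rm F}(\kappa)$ holds, which is automatic if $\kappa=\aleph_0$. Then $\cT$ has a proper class of singly generated localizing subcategories and a proper class of cohomological Bousfield classes.
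\end{theo}

\begin{proof}
Let $\theta=|U|^\kappa$. By Proposition~\ref{box}, there are $\kappa$-free black boxes $S_\mu$ of type $(\theta,\mu)$ for arbitrarily large $\mu$. Put $Z_\mu=Z(S_\mu)$. Theorem~\ref{rigid}, applied to $S_\mu$ alone, gives $B\notin\loc(Z_\mu)$. Since $\loc(Z_\mu)$ is closed, there is an object $Y_\mu$ with
\[
Z_\mu\in\loc(Z_\mu)\subseteq{}^\perp\{Y_\mu\}\quad\text{and}\quad B\notin{}^\perp\{Y_\mu\}.
\]
By Lemma~\ref{count}, ${}^\perp\{Y_\mu\}$ does not contain $Z_{\mu'}$ once $\mu'$ is large enough. So neither the subcategories $\loc(Z_\mu)$ nor the classes ${}^\perp\{Y_\mu\}$ form a set.
\end{proof}

We can now state the main result.

\begin{theo}
\label{main}
Let $\cT$ be a compactly generated triangulated category of countable type. Consider the following assertions:
\begin{itemize}
\item[{\rm (i)}] Every localizing subcategory is closed under pure subobjects.
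\item[{\rm (ii)}] Every localizing subcategory is generated by its countable objects.
\item[{\rm (iii)}] There are at most $2^{2^{\aleph_0}}$ localizing subcategories.
\item[{\rm (iv)}] There is only a set of localizing subcategories.
\item[{\rm (v)}] There is only a set of cohomological Bousfield classes.
\item[{\rm (vi)}] Every localizing subcategory is singly generated.
\item[{\rm (vii)}] Every localizing subcategory is coreflective.
\item[{\rm (viii)}] Every localizing subcategory is closed.
\end{itemize}
Then {\rm (i)} and {\rm (ii)} are equivalent and imply all the others. If {\rm (F)} holds, in particular if $0^\#$ does not exist, then all eight assertions are equivalent.
\end{theo}

\begin{proof}
By Proposition~\ref{tame}, (i) implies (ii), which implies (iii) and (vi). Clearly (iii) $\Rightarrow$ (iv) $\Rightarrow$ (v), and we recalled in Section~\ref{PUR} that (vi) $\Rightarrow$ (vii) $\Rightarrow$ (viii). If (ii) holds, then so does (iv), and hence there is no countable witness, by Theorem~\ref{zfc}. Then (i) follows from Proposition~\ref{tame}(b).

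Assume (F), and suppose that there is a witness, of size $\kappa$. Theorem~\ref{zfc} shows that (v) fails. By recursion on all ordinals $j$, choose
\[
\theta_j=\theta_j^\kappa\ge|U|+\sum_{i<j}2^{\mu_i}
\]
and a $\theta_j$-free black box $S_j$ of type $(\theta_j,\mu_j)$, using ${\rm F}(\theta_j)$ and Proposition~\ref{box}. This sequence is admissible. Let $\cL$ be generated by all the $Z(S_j)$. Then $B\notin\cL$ by Theorem~\ref{rigid}, whereas $B\in{}^\perp(\cL^\perp)$ by Lemma~\ref{count}. So (viii) fails.
\end{proof}

When (viii) fails, two different localizing subcategories have the same right orthogonal. Thus, under (F), orthogonality is not a bijection between the localizing and the colocalizing subcategories of any wild category.

\section{Spectra and derived categories}
\label{EX}

The derived category of a countable commutative noetherian ring is tame, since its localizing subcategories are generated by residue fields~\cite{N1}. In this last section we give a way of finding countable witnesses.

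\begin{propo}
\label{crit}
Let $R$ be a commutative ring and let $H$ be a coproduct-preserving homological functor from $\cT$ to $R$-modules with $H\Sigma\cong H$. Let $\Lambda$ be a commutative $R$-algebra. Suppose that there are countable objects $C_n$ with $HC_n=\Lambda$, morphisms $\phi_n,\gamma_n\colon C_n\to C_{n+1}$ inducing multiplication by elements $f_n,g_n\in\Lambda$, and elements $x_n,y_n\in R$ and $s_n\in\Lambda$, such that for all $n<\omega$
\[
f_nx_n=0=g_ny_n,\qquad f_ny_n=s_n=g_nx_n,\qquad s_0s_1\cdots s_n\ne0.
\]
Then $\cT$ has a countable witness.
\end{propo}

\begin{proof}
For an $R$-module $M$, let $M_x$ be the colimit of $M\xrightarrow{x_0}M\xrightarrow{x_1}\cdots$, and write $[m]_j$ for the class of $m$ at stage $j$. Define $M_y$ and $\Lambda_s$ likewise. Since $\Q/\Z$ is injective, there is a homomorphism $\ell\colon(\Q/\Z)^\omega\to\Q/\Z$ that sends each eventually constant sequence to its eventual value. Define
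\[
\beta_M\colon\Hom_\Z(M_x,\Q/\Z)\longrightarrow\Hom_\Z(M_y,\Q/\Z)
\]
as follows. Represent an element $m\in M_y$ by elements $m_j\in M$ at all large stages $j$, with $m_{j+1}=y_jm_j$, and put $\beta_M(u)(m)=\ell((u[m_j]_j)_j)$. Two choices of the $m_j$ eventually agree, so this is well defined. Thus $\beta$ is a natural transformation between exact functors that take sums to products. Hence the objects $X$ for which $\beta_{HX}$ is bijective form a localizing subcategory~$\cL$.

Let $B$ be the homotopy colimit of the $C_n$ along the $\gamma_n$. Let $W$ be the homotopy colimit of the $C_n\oplus C_n$ along $(a,b)\mapsto(\phi_na,\phi_na+\gamma_nb)$. The inclusions of the second summands induce an injection $hB\to hW$, so $B$ is a pure subobject of the countable object $W$. We have $(HB)_y=0$ and $(HB)_x=\Lambda_s\ne0$, so $B\notin\cL$.

The modules $(HW)_x$ and $(HW)_y$ are colimits of copies of $\Lambda^2$ along the maps
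\[
(a,b)\mapsto(0,s_nb)\qquad\text{and}\qquad(a,b)\mapsto(s_na,s_na)
\]
respectively. Identify them with $\Lambda_s$ by means of the second and the first coordinate respectively. An element of $(HW)_y$ is represented at large stages $j$ by $(a_j,a_j)$ with $a_{j+1}=s_ja_j$. The class of $(a_j,a_j)$ at stage $j$ in $(HW)_x$ is then the same element of $\Lambda_s$, for all large~$j$. So $\beta_{HW}$ is the identity, and $W\in\cL$.
\end{proof}

For example, let $R=k[x_0,y_0,x_1,y_1,\dots]$ for a countable field $k$, and let $\Lambda$ be its quotient by the squares of all the variables. Let $H$ be total homology, $C_n=\Lambda$, $f_n=x_n$ and $g_n=y_n$. We find that the derived categories of $R$ and of $\Lambda$ have countable witnesses.

\begin{propo}
\label{spectra}
The homotopy category of spectra has a countable witness, and so does its localization at any prime $p$.
\end{propo}

\begin{proof}
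Let $R=MU_*$ and $H=MU_*(-)$. We recall from \cite[Chapter~3]{Ra} that $MU_*/p$ is a polynomial algebra with the elements $v_i$, for $i\ge1$, among its generators. The ideals $(p,v_1,\dots,v_{i-1})$ are invariant, and $v_i$ is invariant modulo $(p,v_1,\dots,v_{i-1})$.

We define an ideal $J\subseteq MU_*$, generated by $p$ and by one power of each $v_i$, treating three variables at a time. At step $n$, let $i=3n+1$, and choose a power $q$ of $p$ such that $v_j^q$ lies in the ideal constructed so far for all $j<i$. Put
\[
V_1=v_i^q,\quad V_2=v_{i+1}^q,\quad V_3=v_{i+2}^q,\qquad a=|v_{i+1}|,\quad b=|v_i|+|v_{i+2}|,
\]
and add the generators $V_1^{a+1}$, $V_2^{b+1}$, $V_3^{a+1}$. Note that $b>a$. The elements $x_n=V_1^aV_3^a$ and $y_n=V_2^b$ have the same degree.

Let $C=MU/J$, formed as an $MU$-module by killing this regular sequence \cite[Chapter~V]{EKMM}. It is countable and $p$-local. Let $C_n$ be suitable desuspensions of $C$, and let $\phi_n$ and $\gamma_n$ be multiplication by $x_n$ and $y_n$. Then
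\[
\Lambda=MU_*C=MU_*MU/(\eta_RJ)
\]
is a polynomial algebra over $MU_*/J$ through the right unit $\eta_R$, and $f_n=\eta_Rx_n$, $g_n=\eta_Ry_n$. The ring $R$ acts through the left unit $\eta_L$.

We omit $\eta_R$ from the notation. Since $\Lambda$ has characteristic $p$, the choice of $q$ gives
\[
\eta_LV_1=V_1,\qquad\eta_LV_2\in V_2+(V_1),\qquad\eta_LV_3\in V_3+(V_1,V_2)
\]
in $\Lambda$. Hence $f_n\,\eta_Lx_n\in(V_1^{2a})=0$. Likewise $g_n\,\eta_Ly_n\in(V_1,V_2)^{2b}=0$, because $2b>a+b$. Finally,
\[
f_n\,\eta_Ly_n=V_1^aV_2^bV_3^a=g_n\,\eta_Lx_n,
\]
and the product of these monomials over finitely many steps is nonzero. So Proposition~\ref{crit} applies.
\end{proof}

\begin{coro}
The homotopy category of spectra has a proper class of localizing subcategories and a proper class of cohomological Bousfield classes. If all its localizing subcategories are coreflective, then $0^\#$ exists.
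\end{coro}

\begin{proof}
Combine Proposition~\ref{spectra} with Theorems~\ref{zfc} and~\ref{main}.
\end{proof}

We do not know whether every wild category has a countable witness. If it does, then assertions (i)--(v) of Theorem~\ref{main} are equivalent in ZFC. Nor do we know whether (vii) implies Vop\v{e}nka's principle for every wild category. Our proofs depend throughout on Lemma~\ref{flat}(a), so they do not apply as they stand to categories with uncountably many compact objects or morphisms.

\end{document}
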